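\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ex}{\mathsf{e}}
\newcommand{\bx}{\mathsf{b}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}

\title[Sharp flatness thresholds for higher-order elliptic systems]
{Sharp flatness thresholds for the Dirichlet and Regularity problems for higher-order elliptic systems}
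\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Andrade, Mitrea, Mitrea, and Mitrea recently solved the Dirichlet and Regularity problems for $\Delta^m$ in Ahlfors regular domains whose unit normal has sufficiently small BMO norm $\delta$. We determine how small $\delta$ has to be, for every homogeneous constant coefficient elliptic system of order $2m$ satisfying the (necessary) Shapiro-Lopatinski\u{\i} condition. The nontangential maximal function of $\nabla^{m-1}u$ is dominated pointwise by the $L^p$ maximal function of the datum whenever $p>1+C\delta$, and the $L^p$ Regularity problem is well posed for $1+C\delta<p<1/(C\delta)$. Here $C$ depends only on the system, and for each system both ranges are optimal up to the value of $C$. The Dirichlet data may belong to any function lattice on which the Hardy-Littlewood operator is bounded, including $L^\infty$.
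\end{abstract}

\maketitle

\section{Main Result}

Two traditions in the study of higher-order boundary problems meet in this article. In the first, represented by Agmon-Douglis-Nirenberg \cite{ADN}, the domain is smooth and an algebraic condition in half-spaces governs the Dirichlet problem. In the second, which goes back to Agmon \cite{Ag}, the domain is less regular and one looks for a multi-layer potential with a special kernel. Andrade-Mitrea-Mitrea-Mitrea \cite{AMMM} found such a potential for $\Delta^m$. With it they solved the Dirichlet and Regularity problems in Ahlfors regular domains for which the BMO norm of the normal lies below an unspecified threshold, depending on the Ahlfors regularity character and on the space of data.

Here we determine for which systems such a theorem holds, and how flat the domain must be. Fix $n\geq2$ and $m,M\in\mathbb{N}$, and consider
\[
L=\sum_{|\alpha|=|\beta|=m}\partial^\alpha A_{\alpha\beta}\partial^\beta,\qquad
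L(\xi):=\sum A_{\alpha\beta}\,\xi^{\alpha+\beta},\qquad A_{\alpha\beta}\in\mathbb{C}^{M\times M}.
\]
We always assume weak ellipticity: $\det L(\xi)\neq0$ for $\xi\in\R^n\setminus\{0\}$. The Shapiro-Lopatinski\u{\i} condition for the Dirichlet problem is:
\begin{equation}\tag{SL}\label{SL}
\parbox{12cm}{for each unit vector $\mathbf n$ and each nonzero $\xi\perp\mathbf n$, the only solution of $L(i\xi+\mathbf n\,\partial_t)v=0$ with $v(0)=\dots=v^{(m-1)}(0)=0$ which decays as $t\to+\infty$ is $v=0$.}
\end{equation}
It holds for all Legendre-Hadamard elliptic systems, in particular for $\Delta^m$. For a Whitney array $\dot f=\{f_\gamma\}_{|\gamma|\leq m-1}$ we write $f:=(f_\gamma)_{|\gamma|=m-1}$. The remaining terminology is explained in \S\ref{S2}--\S\ref{S3}.

\begin{theorem}[\underline{Dirichlet and Regularity Problems with a Linear Threshold}]\label{main}
Assume that $L$ satisfies \eqref{SL}. There exists $c\in(0,1)$, depending only on $L$, with the following property. Let $\Omega\subseteq\R^n$ be an Ahlfors regular domain with surface measure $\sigma$ and outward unit normal $\nu$, set $\delta:=\|\nu\|_{{\rm BMO}(\partial\Omega,\sigma)}$, and fix $\kappa>0$. Let $\X$ be a function lattice on $\partial\Omega$ on which the Hardy-Littlewood operator $\M$ is bounded, with norm $\mm(\X)$, and suppose that
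\begin{equation}\label{thr}
\delta\,\mm(\X)\leq c.
\end{equation}
Then for each Whitney array $\dot f$ with $f\in\X$ the problem
\begin{equation}\label{DP}
\left\{\begin{array}{l}
u\in C^\infty(\Omega),\quad Lu=0\ \text{ in }\Omega,\quad \N_\kappa(\nabla^{m-1}u)\in\X,\\[4pt]
(\partial^\gamma u)\big|^{\kappa\text{\rm-nt}}_{\partial\Omega}=f_\gamma\ \text{ $\sigma$-a.e., for each }|\gamma|\leq m-1,
\end{array}\right.
\end{equation}
has a unique solution. This solution has the following properties.
\begin{enumerate}
\item[(i)] For each $p\in(1,\infty)$ with $\delta p'\leq c$, where $p'=p/(p-1)$,
\begin{equation}\label{pw}
\N_\kappa(\nabla^{m-1}u)\leq C(L,p,\kappa)\,\big(\M|f|^p\big)^{1/p}\quad\text{on }\partial\Omega.
\end{equation}
Moreover, $\|\N_\kappa(\nabla^{m-1}u)\|_\X\leq C(L,\kappa,\mm(\X))\|f\|_\X$.
\item[(ii)] Suppose the dual constant $\mm^*(\X)$ of Definition~\ref{lat} is finite and $\delta\,\mm^*(\X)\leq c$. Then $\N_\kappa(\nabla^mu)\in\X$ if and only if $\nabla_\tau f\in\X$, and
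\[
\|\N_\kappa(\nabla^mu)\|_\X\approx\|\nabla_\tau f\|_\X
\]
with constants depending only on $L,\kappa,\mm(\X),\mm^*(\X)$. In particular, the $\X_1$-Regularity Problem {\rm(}that is, \eqref{DP} with $\nabla_\tau f\in\X$ and the added demand $\N_\kappa(\nabla^mu)\in\X${\rm)} is well posed.
\item[(iii)] In the setting of {\rm(ii)}, let $\X=L^q$, $1<q<\infty$, and $\nabla_\tau f\in L^q$. If $E$ is the fundamental solution of $L$, there are densities with $\|h_\beta\|_{L^q}\leq C\|\nabla_\tau f\|_{L^q}$ such that
\[
\nabla^mu(X)=\sum_{|\beta|=m-1}\int_{\partial\Omega}(\nabla^m\partial^\beta E)(X-y)h_\beta(y)\,d\sigma(y),\qquad X\in\Omega.
\]
\end{enumerate}
\end{theorem}

For a Generalized Banach Function Space, $\mm^*(\X)$ is at most a dimensional multiple of the norm of $\M$ on the K\"othe dual $\X'$. Thus $\mm(L^p)\lesssim p'$ and $\mm^*(L^p)\lesssim p$. The resulting ranges of exponents cannot be improved in order of magnitude for any system.

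\begin{theorem}[\underline{Optimality}]\label{sharp}
Consider the following two estimates, for all solutions of \eqref{DP} with $\X=L^p$ and some $C$ independent of the solution{\rm:}
\[
{\rm(D}_p{\rm)}\ \ \|\N_\kappa(\nabla^{m-1}u)\|_{L^p}\leq C\|f\|_{L^p},\qquad
{\rm(R}_p{\rm)}\ \ \|\N_\kappa(\nabla^{m}u)\|_{L^p}\leq C\big(\|f\|_{L^p}+\|\nabla_\tau f\|_{L^p}\big).
\]
If $L$ violates \eqref{SL}, there is a half-space in which ${\rm(D}_p{\rm)}$ fails for all $p\in(1,\infty)$. If $L$ satisfies \eqref{SL}, there exists $C_L$ such that, for $p\in(1,\infty)${\rm:}
\begin{enumerate}
\item[(a)] if $p'\geq C_L$, then ${\rm(D}_p{\rm)}$ fails in some wedge with $\delta p'\leq C_L$;
\item[(b)] if $p\geq C_L$, then ${\rm(R}_p{\rm)}$ fails in some wedge with $\delta p\leq C_L$.
\end{enumerate}
\end{theorem}

Each space in the hierarchy of good spaces of \cite{AMMM} has $\mm(\X),\mm^*(\X)<\infty$ (Lemma~\ref{hier}). Hence Theorem~\ref{main} contains all well-posedness and regularity assertions of \cite[Theorem~1.1]{AMMM}. Already for $\Delta^m$ it says more: the threshold has the optimal order, it does not involve the Ahlfors regularity character, and the Dirichlet problem needs no hypothesis on $\X'$. One threshold serves all $L^p$ with $2\leq p\leq\infty$, and $p=\infty$ gives the Agmon-Miranda maximum principle $\sup_\Omega|\nabla^{m-1}u|\leq C\|f\|_{L^\infty}$, which fails in general Lipschitz domains of high dimension (see \cite{BM}). Boundedness of $\M$ on $\X$ is needed even for harmonic Poisson integrals in a half-space, since there $\N_\kappa u\gtrsim\M f$ when $f\geq0$. We do not find the best value of $c$. Nor do we extend the double multi-layer representation of \cite{AMMM} beyond the range treated there; within that range, uniqueness identifies our solution with theirs.

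In flat Ahlfors regular domains, layer potentials had earlier been applied to the Laplacian and to second-order systems with a distinguished coefficient tensor \cite{HMT,M5,GHA}. For higher-order real symmetric systems in Lipschitz domains see Pipher-Verchota \cite{PV} and Shen \cite{Sh}. Sobolev estimates for strongly elliptic systems are due to Maz'ya-Mitrea-Shaposhnikova \cite{MMS} in Lipschitz domains whose normal has small mean oscillation, and to Dong-Kim \cite{DK} in Reifenberg flat domains. The model for \eqref{pw} is the second-order half-space theory of Martell-Mitrea-Mitrea-Mitrea \cite{M4}.

Our proof inverts no boundary integral operator. A Campanato-type decay estimate bounds the oscillation of $\nabla^mu$ by weak oscillations of $\nabla_\tau f$ and of $\nu$, modeled on Wilson's intrinsic square function \cite{Wi}. Jones' reflection \cite{Jo} converts this into nontangential bounds, and into a bilinear estimate in the spirit of Dahlberg \cite{Da}. The error is linear in $\delta$, and it is absorbed as in the lemmas of Gurov-Reshetnyak \cite{GR} and Garsia-Neveu \cite{Ga}. From \cite{AMMM} we borrow the cancellation behind \eqref{cancel}.

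\section{Background Material}\label{S2}

An Ahlfors regular domain is a nonempty proper open set $\Omega\subset\R^n$ whose boundary $\Sigma$ is Ahlfors regular and agrees with the measure theoretic boundary up to an $\mathcal H^{n-1}$-null set. With $\sigma:=\mathcal H^{n-1}\lfloor\Sigma$ one has $\nabla\one_\Omega=-\nu\sigma$. Write $\Omega_+:=\Omega$, $\Omega_-:=\R^n\setminus\overline\Omega$, $d(X):={\rm dist}(X,\Sigma)$, and let $\hat X\in\Sigma$ be a point nearest to $X$. For $x\in\Sigma$ and $r>0$ put
\[
\Delta(x,r):=\Sigma\cap B(x,r),\quad \Omega_\pm(x,r):=\Omega_\pm\cap B(x,r),\quad W(x,r):=\Omega(x,r)\cap\{d>r/4\}.
\]
The norm $\delta=\sup_\Delta\fint_\Delta|\nu-\nu_\Delta|\,d\sigma$ and the uncentered operator $\M$ refer to all such surface balls, and $\M_ph:=(\M|h|^p)^{1/p}$. Let $\Gamma_\kappa(x):=\{Y\in\Omega:|Y-x|<(1+\kappa)d(Y)\}$ and $\N_\kappa v(x):=\sup_{\Gamma_\kappa(x)}|v|$. In $\N^r_\kappa$ the supremum is restricted to $d<r$, and $\N:=\N_3$. The trace in \eqref{DP} is the limit from within $\Gamma_\kappa(x)$. Polynomials of degree at most $k$ form the space $\PP_k$. We fix
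\[
s:=\frac{2n}{2n-1}=(2n)',\qquad s_1:=\frac{3n}{3n-2},\qquad
\langle v\rangle_{x,r}:=\Big(r^{-n}\int_{\Omega(x,r)}|v|^s\Big)^{1/s}.
\]
Constants depend only on $L$ and on any apertures or kernels in the statement at hand; further dependence is displayed, as in $C_p$.

That small $\delta$ forces flatness is known, with thresholds depending on the Ahlfors regularity character \cite{HMT,BEGTZ,GHA}. We need a version without this dependence.

\begin{lemma}\label{geom}
If $\delta$ is below a dimensional constant, then $\sigma(\Delta(x,r))\approx r^{n-1}$ for all $x\in\Sigma$, $r>0$, with dimensional constants. If $\Omega_k$ are Ahlfors regular domains with $0\in\partial\Omega_k$ and $\delta_k\to0$, then a subsequence converges to a half-space $\HH$ with $0\in\partial\HH$, in the sense that $\sigma_k\rightharpoonup\mathcal H^{n-1}\lfloor\partial\HH$ and each compact subset of $\HH_\pm$ eventually lies in $(\Omega_k)_\pm$.
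\end{lemma}

\begin{proof}
Testing $\nabla\one_\Omega=-\nu\sigma$ with radial cutoffs gives $|\int_\Delta\nu\,d\sigma|\leq Cr^{n-1}$. As $|\nu_\Delta|\geq1-\delta$, the upper bound follows. For a sequence as in the statement we may therefore assume $\one_{\Omega_k}\to\one_D$ in $L^1_{\rm loc}$ and $\sigma_k\rightharpoonup\mu$. Since $\delta_k\to0$, in each ball $B(0,R)$ the measure $\nabla\one_D$ is a constant unit vector times $\mu$. If $\mu\neq0$, it follows that $\one_D$ is a monotone function of one linear coordinate. Thus $D$ is a half-space and $\mu$ is its surface measure.

Let $\vartheta(x,r)$ be the ratio of $\sigma(\Delta(x,r))$ to the area of a flat disc of radius $r$. At points $x$ of the reduced boundary, $\vartheta(x,0+)=1$. Suppose that, for domains with $\delta_k\to0$, the ratio drops below $1/2$ at such a point. Translate and dilate so that the point is $0$, $\vartheta_k(0,r)\geq1/2$ for $r<1$, and $\vartheta_k(0,1)\leq1/2$. Then $0\in{\rm supp}\,\mu$, so $\mu$ is the surface measure of a hyperplane through $0$. This contradicts $\mu(B(0,1))\leq\liminf\sigma_k(B(0,1))$. Since the reduced boundary is dense in $\Sigma$, the lower bound follows.

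For any sequence, the lower bound gives $0\in{\rm supp}\,\mu$ and shows that $\partial\Omega_k$ eventually misses each closed ball disjoint from $\partial D$. The $L^1$ convergence decides on which side that ball lies.
\end{proof}

Until the end of the proof of Theorem~\ref{main} we assume $\delta\leq\delta_0$, where $\delta_0=\delta_0(L)$ is decreased finitely many times. By Lemma~\ref{geom} and scaling, $\Omega_\pm$ are Reifenberg flat domains at all scales. Hence they are NTA domains \cite[Theorem~3.1]{KT} and $\Sigma$ is uniformly rectifiable \cite{DJ}, with dimensional constants. Also, $W(x,r)\subset\Gamma_3(x)$ has volume $\approx r^n$.

We record some standard consequences. Since $X\in\Gamma_\kappa(y)$ for all $y\in\Delta(\hat X,\kappa d(X))$,
\begin{equation}\label{N1}
|v(X)|\leq\fint_{\Delta(\hat X,\kappa d(X))}\N_\kappa v\,d\sigma,\qquad
\N_{\kappa'}v\lesssim\M(\N_\kappa v),\qquad
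\langle v\rangle_{x,r}\lesssim\fint_{\Delta(x,Cr)}\N_\kappa v\,d\sigma,
\end{equation}
with obvious truncated versions. (For the last, interpolate the $L^1$ and $L^\infty$ bounds on each layer $d\approx2^{-j}r$ and use $s<n/(n-1)$.) If $v\in C^1(\Omega)$ has nontangential limit zero at $y$, integration along Harnack chains gives, for some larger $\kappa'$,
\begin{equation}\label{N3}
|v(X)|\lesssim d(X)\,\N^{Cd(X)}_{\kappa'}(\nabla v)(y),\qquad X\in\Gamma_\kappa(y).
\end{equation}
Chaining Whitney cubes to a corkscrew point gives the weighted Poincar\'e inequality
\begin{equation}\label{poinc}
\inf_a\int_{\Omega_\pm(x,r)}|v-a|\lesssim\int_{\Omega_\pm(x,Cr)}|\nabla v(Y)|\,d(Y)\,dY.
\end{equation}

For $a\geq0$ on $\Sigma\times(0,\infty)$ let $\mathcal A^ra(x):=(\int_0^r\fint_{\Delta(x,t)}a(y,t)^2d\sigma(y)\frac{dt}t)^{1/2}$ and $\mathcal A:=\mathcal A^\infty$, and let $\mathcal Ca(x):=\sup_{\Delta(z,r)\ni x}\fint_{\Delta(z,r)}\mathcal A^ra\,d\sigma$. As in \cite{CMS},
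\begin{equation}\label{tent}
\int_0^\infty\!\!\int_\Sigma ab\,\frac{d\sigma\,dt}t\lesssim\int_\Sigma\mathcal Ca\,\mathcal Ab\,d\sigma.
\end{equation}
Indeed, $\mathcal A^ta\leq2\,\mathcal Ca$ on at least half of each $\Delta(y,t)$, so Fubini and Cauchy-Schwarz apply.

For $g\in L^1_{\rm loc}(\sigma)$ define
\[
[g]_{x,r}:=\sup_\varphi r^{1-n}\Big|\int_\Sigma g\cdot\varphi\,d\sigma\Big|,\qquad \omega_g(x,r):=\inf_{a\text{ constant}}[g-a]_{x,r},
\]
where $\varphi$ is supported in $B(x,r)$ and $|\varphi(y)-\varphi(z)|\leq(|y-z|/r)^{1/4}$ on $\R^n$.

\begin{lemma}\label{wilson}
For $1<p<\infty$,
\[
\fint_{\Delta(x,r)}\Big(\int_0^r\omega_g(y,t)^2\frac{dt}t\Big)^{p/2}d\sigma(y)\leq C_p\inf_a\fint_{\Delta(x,2r)}|g-a|^p\,d\sigma.
\]
In particular, by John-Nirenberg, $\omega_\nu^2\,d\sigma\,dt/t$ is a Carleson measure of norm at most $C\delta^2$.
\end{lemma}

\begin{proof}
There are finitely many dyadic grids on $\Sigma$ such that each $\Delta(y,t)$ lies in a cube $Q$ of size $\approx t$ from one of them \cite{HK}. Expand $g-g_Q$ on $Q$ in martingale differences $D_kg$, which have mean zero on the cubes of generation $k$, of size $\ell_k$. This gives $\omega_g(y,t)\lesssim\sum_{\ell_k\lesssim t}(\ell_k/t)^{1/4}\M(D_kg)(y)$. Hence $\int_0^\infty\omega_g^2\,dt/t\lesssim\sum_{\rm grids}\sum_k(\M D_kg)^2$. Apply this, with the Fefferman-Stein and Burkholder inequalities, to $(g-a)\one_{\Delta(x,2r)}$.
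\end{proof}

For $v$ defined in $\Omega_-$ set $\bx[v](x,t):=t^{-n}\int_{\Omega_-(x,t)}|v(Y)|\,d(Y)\,dY$.

\begin{lemma}\label{kern}
Let $k$ be smooth on $\R^n\setminus\{0\}$, odd, and homogeneous of degree $1-n$, and let $K=\nabla k$.
\begin{enumerate}
\item[(1)] $\|\mathcal A\,\bx[K*(h\sigma)]\|_{L^p(\sigma)}\leq C_p\|h\|_{L^p(\sigma)}$ for $1<p<\infty$.
\item[(2)] $\|\N(K*h)\|_{L^1(\sigma)}\lesssim r^{(n-1)/2}\|d^{-1/2}h\|_{L^2}$ for $h\in C_c^\infty(\Omega_-(x,r))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the square function estimate on uniformly rectifiable sets \cite[Theorem~1.3]{HMMM}:
\begin{equation}\label{SF}
\Big\|\Big(\int_{|Y-\cdot|<4d(Y)}|K*(h\sigma)(Y)|^2d(Y)^{2-n}\,dY\Big)^{1/2}\Big\|_{L^p(\sigma)}\leq C_p\|h\|_{L^p(\sigma)}.
\end{equation}

(1) Let $a(z,\tau):=\tau^{1-n}\int_{\Omega_-(z,\tau)\cap\{d>\tau/4\}}|K*(h\sigma)|$. By \eqref{SF}, $\|(\int_0^\infty a^2\,d\tau/\tau)^{1/2}\|_{L^p}\leq C_p\|h\|_{L^p}$. By Fubini, on $\Delta(x,t)$ we have $\bx[K*(h\sigma)](\cdot,t)\lesssim t^{-1}\int_0^{4t}\M(a(\cdot,\tau))(x)\,d\tau$. Now use the Hardy and Fefferman-Stein inequalities.

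(2) Normalize $\|d^{-1/2}h\|_{L^2}=1$. The dual of \eqref{SF} for $p=2$ gives $\|K*h\|_{L^2(\sigma)}\lesssim1$. The function $H(y):=\sup_t(t^{1-n}\int_{B(y,t)}|h|^2/d)^{1/2}$ has $L^{2,\infty}(\sigma)$ norm $\lesssim1$, and $t^{-n}\int_{B(y,t)}|h|\lesssim H(y)$. Given $X\in\Gamma_3(y)$, let $t=d(X)$, $h_1=h\one_{B(y,8t)}$, $h_2=h-h_1$. The size of $K$, the $L^2$ bound applied to $h_1$, and the smoothness of $K$ give, respectively,
\[
|K*h_1(X)|+\fint_{\Delta(y,t)}|K*h_1|\,d\sigma+\sup_{z\in\Delta(y,t)}|K*h_2(X)-K*h_2(z)|\lesssim H(y).
\]
So $\N(K*h)\lesssim\M(K*h)+H$, which controls the integral over $\Delta(x,Cr)$. Elsewhere, $\N(K*h)(y)\lesssim|y-x|^{-n}\|h\|_{L^1}\lesssim|y-x|^{-n}r^{(n+1)/2}$.
\end{proof}

Finally, $L$ has a two-sided fundamental solution $E$, smooth off the origin, whose derivatives of order $2m-1$ are kernels $k$ as in Lemma~\ref{kern} and whose lower derivatives are $O(|X|^{1-n})$ near $0$; see \cite{DM}. Null-solutions in a ball $B$ of radius $r$ obey the interior estimates $\sup_{\frac12B}|\nabla^jv|\leq C_jr^{-j}\fint_B|v|$.

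\section{Whitney Arrays styled after Function Lattices}\label{S3}

Fix a dyadic grid on $\Sigma$ with dimensional parameters. A cube $Q$ has size $\ell(Q)$ and parent $\hat Q$, with $\ell(\hat Q)\geq4\ell(Q)$.

\begin{definition}\label{lat}
A {\tt function lattice} is a nonzero Banach space $\X$ of $\sigma$-measurable functions such that $|h_1|\leq|h_2|$ and $h_2\in\X$ imply $h_1\in\X$ and $\|h_1\|_\X\leq\|h_2\|_\X$. Denote by $\mm^*(\X)$ the supremum of the norms on $\X$ of the operators
\begin{equation}\label{Top}
\T h:=\sum_Q\frac{\one_Q}{\sigma(Q)}\int_{E_Q}h\,d\sigma,\qquad E_Q\subseteq Q\ \text{ measurable and pairwise disjoint}.
\end{equation}
\end{definition}

\begin{lemma}\label{hier}
{\rm(1)} If $\mm(\X)<\infty$, then $\M_p$ is bounded on $\X$ for $p\leq p_\X:=1+1/(C\mm(\X))$.

{\rm(2)} If $\X$ is a Generalized Banach Function Space, then $\mm^*(\X)\leq C\mm(\X')$.

{\rm(3)} Each space in the hierarchy of \cite{AMMM} has $\mm(\X),\mm^*(\X)<\infty$.
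\end{lemma}

\begin{proof}
(1) Rubio de Francia's majorant $w=\sum_{j\geq0}(2\mm(\X))^{-j}\M^j|h|$ satisfies $\|w\|_\X\leq2\|h\|_\X$ and $\M w\leq2\mm(\X)w$. The sharp reverse H\"older inequality \cite{HPR} gives $\M_pw\lesssim\M w$ for $p\leq1+1/(C[w]_{A_1})$.

(2) Use $\int(\T h)k\,d\sigma\lesssim\int h\,\M k\,d\sigma$ for $h,k\geq0$, and $\X=\X''$.

(3) The hierarchy starts from the spaces in (2) with $\mm(\X),\mm(\X')<\infty$ and the closures $\mathring\X$ of $L^\infty_{\rm comp}$ in them. It is generated by sums, intersections, closures of $\X\cap\mathbb Y$ in $\X$, and real interpolation. These operations preserve lattices and the boundedness of $\M$ and $\T$. So it suffices to show that $\M h,\T h\in\mathring\X$ for $h=\one_\Delta$. Both are $O(|y|^{1-n})$ at infinity, and their tails tend to zero in $\X$ because $\M\M h\in\X$ is $\gtrsim|y|^{1-n}\log|y|$ there. Also, $\M h\leq1$, while expanding the square gives $(\T h)^2\leq2\T(h\T h)\in\X$. Hence $\|\one_{\{\T h>j\}}\T h\|_\X\to0$.
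\end{proof}

Let $\partial_{\tau_{jl}}:=\nu_j\partial_l-\nu_l\partial_j$, extended to $L^1_{\rm loc}(\sigma)$ by integration by parts against $C^1_c(\R^n)$, and let $\nabla_\tau$ be the collection of these operators. A {\tt Whitney array} is a family $\dot f=\{f_\gamma\}_{|\gamma|\leq m-1}$ in $L^1_{\rm loc}(\sigma)$ with $\partial_{\tau_{jl}}f_\gamma=\nu_jf_{\gamma+e_l}-\nu_lf_{\gamma+e_j}$ for $|\gamma|\leq m-2$. We put
\[
g:=\nabla_\tau f,\qquad T_y(X):=\sum_{|\gamma|\leq m-1}f_\gamma(y)\frac{(X-y)^\gamma}{\gamma!}.
\]
Estimates involving $g$ are asserted only when $g\in L^1_{\rm loc}(\sigma)$. For a smooth function $F$, these symbols refer to the array $\{\partial^\gamma F|_\Sigma\}$.

\begin{lemma}\label{poly}
To each ball $B=B(x,r)$, $x\in\Sigma$, one can attach $P_B\in\PP_{m-1}$ such that $|\nabla^{m-1}P_B|\lesssim\fint_{\Delta(x,r)}|f|\,d\sigma$, and $P_{B(x,r)}\to T_x$ as $r\to0$ at Lebesgue points $x$ of $\dot f$. If $B'$ has radius $\approx r$ and center within $Cr$ of $x$, then on $CB$
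\begin{equation}\label{PB}
|\nabla^j(P_B-P_{B'})|\lesssim r^{m-1-j}\min\Big\{\inf_a\fint_{\Delta(x,C'r)}|f-a|\,d\sigma,\ r\,[g]_{x,C'r}\Big\},\qquad j\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Take bump functions $\phi^\pm_B$ of integral one in corkscrew balls of $\Omega_\pm(x,r)$, and a field $k_B\in C^\infty_c(B)$ with $\dv k_B=\phi^+_B-\phi^-_B$ and $|\nabla^jk_B|\leq C_jr^{1-n-j}$. Then $\int\nu\cdot k_B\,d\sigma=1$, so $P_B(X):=\int T_y(X)\,(\nu\cdot k_B)(y)\,d\sigma(y)$ has the first two properties.

Along Harnack chains construct fields $k^\pm\in C^\infty_c(\Omega_\pm)$, with the same bounds, such that $\dv k^\pm=\phi^\pm_{B'}-\phi^\pm_B$. The field $k_B-k_{B'}+k^+-k^-$ is divergence free. By the Poincar\'e lemma with compact supports (see \cite{CM}) it is the divergence of an antisymmetric matrix $\eta\in C_c^\infty(C'B)$ with $|\eta|+r|\nabla\eta|\lesssim r^{2-n}$. Thus $\nu\cdot(k_B-k_{B'})=\sum_{j<l}\partial_{\tau_{jl}}\eta_{jl}$ on $\Sigma$.

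Let $p_\gamma(y):=(X-y)^\gamma/\gamma!$. For each tangential derivative $\partial_\tau$, the compatibility conditions give $\sum_{|\gamma|\leq m-1}f_\gamma\partial_\tau p_\gamma=-\sum_{|\gamma|\leq m-2}p_\gamma\partial_\tau f_\gamma$. Integrating by parts,
\begin{equation}\label{cancel}
\int_\Sigma T_y(X)\,\partial_\tau\eta_{jl}(y)\,d\sigma(y)=\sum_{|\beta|=m-1}\int_\Sigma f_\beta\,\partial_\tau(\eta_{jl}\,p_\beta)\,d\sigma.
\end{equation}
On the right we may subtract constants from $f_\beta$, or move $\partial_\tau$ onto $f_\beta$. This proves \eqref{PB} for $j=0$, and the other cases follow since $P_B-P_{B'}\in\PP_{m-1}$.
\end{proof}

Summing \eqref{PB} over dyadic radii, and using the bound on $\nabla^{m-1}P_B$, we obtain for $y\in\Sigma\cap2B$, $t\leq r$, and $j\leq m-1$,
\begin{equation}\label{tele}
|\nabla^j(P_{B(y,t)}-P_B)(y)|\lesssim r^{m-1-j}\min\big\{\M(f\one_{CB})(y),\ r\,\M g(y)\big\}.
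\end{equation}
Let $\zeta_B\in C_c^\infty(2B)$ be a standard cutoff equal to one on $B$, and set $\mathscr F_0:=C_c^\infty(\R^n)+\PP_{m-1}$.

\begin{lemma}\label{ext}
{\rm(1)} If $\M f(x_0)<\infty$, there are $F^i\in\mathscr F_0$ with $\partial^\gamma F^i\to f_\gamma$ $\sigma$-a.e. for $|\gamma|\leq m-1$, and such that $|\nabla^{m-1}F^i|\lesssim\M f+\M f(x_0)$ and $|\nabla^mF^i|\lesssim\M g$ on $\Sigma$.

{\rm(2)} For $F\in C^\infty(\R^n)$ there is $\hat F\in W^{m,\infty}_{\rm loc}(\R^n)$, equal to $F$ in $\Omega_-$, such that
\[
\Big(r^{-n}\int_{\Omega(x,r)}|\nabla^m\hat F|^{s_1}\Big)^{1/s_1}\lesssim[g]_{x,Cr},\qquad x\in\Sigma,\ r>0.
\]
\end{lemma}

\begin{proof}
(1) Let $F_t:=\sum_k\varphi_kP_{B(x_k,t)}$, where $\{x_k\}$ is a maximal $t$-separated subset of $\Sigma$ and $\varphi_k\in C_c^\infty(B(x_k,3t))$ is a standard partition of unity near $\Sigma$. By \eqref{PB}, for $y\in\Sigma$ and $j\leq m$,
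\begin{equation}\label{Ft}
|\nabla^j(F_t-P_{B(y,t)})(y)|\lesssim t^{m-1-j}\min\Big\{\inf_a\fint_{\Delta(y,Ct)}|f-a|\,d\sigma,\ t\,\M g(y)\Big\}.
\end{equation}
In view of \eqref{tele}, the functions $F^i:=P_{B_i}+\zeta_{B_i}(F_{1/i}-P_{B_i})$, with $B_i:=B(x_0,i)$, are as required.

(2) In $\Omega$ set $\hat F:=\sum_I\varphi_IP_{B(x_I,\ell(I))}$. Here $I$ runs over the Whitney cubes, $\{\varphi_I\}$ is the associated partition of unity, and $x_I\in\Sigma$ is nearest to $I$. Taylor's formula gives $\nabla^j(\hat F-F)=O(d^{m-j})$ locally for $j\leq m$, so $\hat F\in W^{m,\infty}_{\rm loc}$. By \eqref{PB}, $\sup_I|\nabla^m\hat F|\lesssim[g]_{x_I,C\ell(I)}$. Consider the cubes of side $t$ which meet $B(x,r)$. Nearly extremal test functions for the quantities $[g]_{x_I,Ct}$ have bounded overlap. Adding them with unimodular factors gives
\[
\sum_It^{n-1}\sup_I|\nabla^m\hat F|\lesssim(r/t)^{1/4}r^{n-1}[g]_{x,Cr}.
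\]
As $n/s_1=n-2/3$, the $L^{s_1}$ norm of $\nabla^m\hat F$ on these cubes is $\lesssim r^{n/s_1}(t/r)^{1/3-1/4}[g]_{x,Cr}$. Sum over dyadic $t\lesssim r$.
\end{proof}

\section{Variational Solutions}\label{S4}

From now on $L$ satisfies \eqref{SL}. The solutions of $L(i\xi+\mathbf n\partial_t)v=0$ which decay at $+\infty$, and those which decay at $-\infty$, form two spaces of total dimension $2mM$. Applying \eqref{SL} to $\pm\mathbf n$, each has dimension $mM$ and is parametrized bijectively by Dirichlet data. This is the complementing condition of \cite{ADN}. It also shows that $L(i\xi+\mathbf n\partial_t)v=h\in C_c^\infty(0,\infty)$ always has a decaying solution with zero Dirichlet data. Integrating by parts against such solutions, we see that the transpose $L^\top$ satisfies \eqref{SL}. Everything below therefore applies to $L^\top$ as well.

We use the following boundary estimate. Let $1<q<\infty$, let $\HH$ be a half-space with $0\in\partial\HH$, and let $B_r=B(0,r)$. If $v\in W^{m,q}(B_1)$ vanishes in $\HH_-$ and $Lv=0$ in $\HH\cap B_1$, then
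\begin{equation}\label{half}
|\nabla^mv|+|\nabla^{m+1}v|\leq C_q\|\nabla^mv\|_{L^q(B_1)}\quad\text{in }\HH\cap B_{1/2},
\end{equation}
uniformly in $\HH$. For $v$ smooth up to $\partial\HH$ this is the local Schauder estimate of \cite{ADN}. In general, mollify tangentially; the result is smooth up to $\partial\HH$ because $\partial\HH$ is noncharacteristic.

Write $\dv^m\mu:=\sum_{|\alpha|=m}\partial^\alpha\mu_\alpha$, so that $L=\dv^mA\nabla^m$. Let $\fa(v,w):=\int_{\R^n}A\nabla^mv\cdot\nabla^mw$ (bilinear), and let $\fa_\Omega$ be the same integral over $\Omega$. Put $\dot W^{m,q}:=\{v\in W^{m,q}_{\rm loc}(\R^n):\nabla^mv\in L^q\}$, and let $V^q$ be the subspace of functions vanishing in $\Omega_-$, normed by $\|\nabla^mv\|_{L^q}$. If $v\in V^q$, Sobolev's integral representation based on an exterior corkscrew ball bounds $d^{j-m}|\nabla^jv|$ by the maximal function of $\nabla^mv$. Hence $\|d^{j-m}\nabla^jv\|_{L^q}\leq C_q\|\nabla^mv\|_{L^q}$ for $j\leq m$. Consequently, cutoffs near $\Sigma$ and near infinity converge in $V^q$, and $C_c^\infty(\Omega)$ is dense.

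\begin{proposition}\label{iso}
For $q\in[s,2n]$ and $\mu\in L^q$ there is a unique $v\in V^q$ with $Lv=\dv^m\mu$ in $\Omega$, and $\|\nabla^mv\|_{L^q}\lesssim\|\mu\|_{L^q}$. If $q_1,q_2\in[s,2n]$, the only null-solution in $V^{q_1}+V^{q_2}$ is zero.
\end{proposition}

\begin{proof}
Fix $a\in(1,s)$. For $K\geq8$ and $X\in\Omega$ let $S_Kh(X):=(\fint_{B(\hat X,Kd(X))}|h|^a)^{1/a}$. We claim that there is $C_0$, independent of $K$, such that if $\delta\leq\delta(K)$, then
\begin{equation}\label{SK}
|\nabla^mw|\leq C_0S_K(\nabla^mw)+C_KS_K(\one_{\Omega_-}\nabla^mw)\quad\text{in }\Omega
\end{equation}
for all $w\in W^{m,a}_{\rm loc}(\R^n)$ with $Lw=0$ in $\Omega$. Otherwise there are counterexamples $\Omega_k,w_k,X_k$ with $\delta_k\to0$ and $C_K=k$. Normalize so that the ball is $B_1$ and $\fint_{B_1}|\nabla^mw_k|^a=1$. By interior estimates $|\nabla^mw_k(X_k)|$ is bounded, so $\one_{(\Omega_k)_-}\nabla^mw_k\to0$ in $L^a(B_1)$. Along a subsequence, $\Omega_k\to\HH$, $X_k\to X\in\HH\cap B_{1/2}$, and, modulo $\PP_{m-1}$, $w_k\rightharpoonup w$ in $W^{m,a}(B_1)$ and smoothly inside $\HH\cap B_1$. After subtracting a polynomial, $w$ vanishes in $\HH_-\cap B_1$. Since $|\nabla^mw(X)|\geq C_0$, this contradicts \eqref{half} for large $C_0$.

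Let $h_a(x,t):=(\fint_{B(x,t)}|h|^a)^{1/a}$. This is at most the infimum over $W(x,t)$ of the Euclidean $L^a$ maximal function of $h$. By Fubini's theorem,
\[
\int_\Omega(S_Kh)^q\lesssim\int_0^\infty\!\!\int_\Sigma h_a(x,2Kt)^q\,d\sigma\,dt=\frac1{2K}\int_0^\infty\!\!\int_\Sigma h_a^q\,d\sigma\,dt\lesssim\frac1K\|h\|^q_{L^q}.
\]
Fix $K$ so that the sublinear operator $C_0S_K$ has norm at most $1/2$ on each $L^q$, $q\in[s,2n]$, and hence on sums of two such spaces. Then \eqref{SK} proves the last assertion. It also gives $\|\nabla^mw\|_{L^q(\Omega)}\lesssim\|\nabla^mw\|_{L^q(\Omega_-)}$ if $w\in\dot W^{m,q}$. Apply this to $w=v-\Phi$, where $L\Phi=\dv^m\mu$ in $\R^n$ and $\|\nabla^m\Phi\|_{L^q}\lesssim\|\mu\|_{L^q}$ by Mikhlin's theorem. The a priori estimate follows. The same estimate for $L^\top$ and $q'$ yields existence by duality.
\end{proof}

\begin{lemma}\label{loc}
Let $B=B(x,r)$ with $x\in\Sigma$. Let $v\in W^{m,s}(B)$ vanish in $\Omega_-$ and solve $Lv=\dv^m\mu$ in $\Omega\cap B$. If $r=1$, $\zeta\in C_c^\infty(B)$, and $q\in[s,2n]$, then
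\begin{equation}\label{cacc}
\|\nabla^m(\zeta v)\|_{L^q}\leq C_\zeta\big(\|v\|_{W^{m-1,q}({\rm supp}\,\zeta)}+\|\mu\|_{L^q(\Omega\cap B)}\big).
\end{equation}
If $\mu=0$ and $r$ is arbitrary, then
\begin{equation}\label{decay}
|\nabla^{m-1}v(X)|\lesssim(d(X)/r)^{1/2}\langle\nabla^{m-1}v\rangle_{x,r},\qquad X\in\Omega(x,r/4).
\end{equation}
\end{lemma}

\begin{proof}
In $\Omega$ we have $L(\zeta v)=\zeta\dv^m\mu+[L,\zeta]v$, and the commutator has order $2m-1$. By Hardy's inequality, $L(\zeta v)$ is a functional on $V^{q'}$ whose norm is bounded by the right side of \eqref{cacc}. As $\zeta v\in V^s$, Proposition~\ref{iso} gives \eqref{cacc}. For \eqref{decay}, rescale to $r=1$ and note that $\|v\|_{W^{m-1,s}(B)}\lesssim\langle\nabla^{m-1}v\rangle_{x,1}$. Alternate \eqref{cacc} with Sobolev's embedding until $q=2n$. This bounds $\nabla^{m-1}v$ in $C^{1/2}(\frac12B)$, and $\nabla^{m-1}v$ vanishes on $\Sigma$.
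\end{proof}

Let $\mathscr F:=C^\infty(\R^n)\cap\dot W^{m,2n}$. For $F\in\mathscr F$, let $u_F$ be the unique element of $F+V^{2n}$ with $Lu_F=0$ in $\Omega$. Then $u_F\in C^{m-1}(\R^n)$ and $u_P=P$ for $P\in\PP_{m-1}$. If $F\in\mathscr F_0$, then also $u_F-F\in V^s$.

\section{Nontangential Estimates for Variational Solutions}\label{S5}

In this section $F\in\mathscr F$, $u=u_F$, and $U=\nabla^mu$. Define
\[
\ex(x,r):=\inf_a\langle U-a\rangle_{x,r},\qquad U_{x,r}:=\fint_{W(x,r)}U.
\]
Then $\langle U-U_{x,r}\rangle_{x,r}\leq C_n\ex(x,r)$ and $\ex(x,r)\lesssim r^{-1/2}\|U\|_{L^{2n}}$. We use without comment that $\ex(y,t)+|U_{y,t}-U_{x,r}|\lesssim\ex(x,r)$ when $B(y,t)\subseteq B(x,r)$ and $t\approx r$. In particular, $\ex(y,t)^2\lesssim\int_t^{2t}\ex(y,\tau)^2\,d\tau/\tau$. By Fubini, $\fint_{\Delta(x,r)}\ex(\cdot,t)^s\,d\sigma\lesssim(r/t)\,\ex(x,2r)^s$ for $t\leq r$. Since $s>1$,
\begin{equation}\label{small}
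\frac1r\int_0^r\fint_{\Delta(x,r)}\ex(y,t)\,d\sigma(y)\,dt\lesssim\ex(x,2r).
\end{equation}

\begin{lemma}\label{excess}
There is $\theta\in(0,1)$, depending only on $L$, such that
\[
\ex(x,\theta r)\leq\tfrac12\ex(x,r)+C\omega_g(x,r)+C\omega_\nu(x,r)|U_{x,r}|,\qquad x\in\Sigma,\ r>0.
\]
\end{lemma}

\begin{proof}
Consider any $F\in C^\infty(\R^n)$ and $w\in W^{m,s}_{\rm loc}(\R^n)$ with $w=F$ in $\Omega_-$ and $Lw=0$ in $\Omega$. With $\ex_w$ formed from $\nabla^mw$, we claim that
\begin{equation}\label{exw}
\ex_w(x,\theta r)\leq(2C_n)^{-1}\langle\nabla^mw\rangle_{x,r}+C\omega_g(x,r).
\end{equation}
The lemma follows by taking $w=u-P$ with $\nabla^mP=U_{x,r}$. Indeed, this changes $g$ by a linear function of $\nu$ with coefficients $O(|U_{x,r}|)$. For the claim we use that, for $\varphi\in C_c^\infty(\R^n)$ and $|\beta|=m-1$,
\begin{equation}\label{curl}
\int_\Sigma\varphi\,\partial_{\tau_{jl}}\partial^\beta F\,d\sigma=\int_\Omega\big(\partial_j\varphi\,\partial_l\partial^\beta w-\partial_l\varphi\,\partial_j\partial^\beta w\big).
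\end{equation}
This is the divergence theorem in $\Omega_-$, since the last integrand has integral zero over $\R^n$.

Fix a small $\theta$ and suppose \eqref{exw} fails for $\Omega_k,w_k$, with $\delta_k\to0$ and $C=k$. Normalize $x=0$, $r=1$, $\langle\nabla^mw_k\rangle_{0,1}=1$. The left side is bounded, so $[g_k-a_k]_{0,1}\to0$ for some constants $a_k$. Testing \eqref{curl} with a fixed bump shows that $a_k$ is bounded; hence so is $[g_k]_{0,1}$. Apply Lemma~\ref{ext}(2), and \eqref{cacc} to $w_k-\hat F_k$, using the embedding $W^{1,s}\subset L^{s_1}$. It follows that $\nabla^mw_k$ is bounded in $L^{s_1}(\Omega_k\cap B_\rho)$ for a dimensional $\rho\in(0,1/2)$.

Along a subsequence, $\Omega_k\to\HH$, $a_k\to a$, and $w_k\to w$ smoothly inside $\HH\cap B_1$ modulo $\PP_{m-1}$. By Vitali's theorem, $\one_{\Omega_k}\nabla^mw_k\to\one_\HH\nabla^mw$ in $L^1(B_1)$ and in $L^s(B_\rho)$. Passing to the limit in \eqref{curl}, the trace of $\nabla^{m-1}w$ on $\partial\HH\cap B_1$ has constant tangential derivatives $a$, with $|a|\lesssim1$. In coordinates where $\HH=\{x_n>0\}$, the trace $\phi_j$ of $\partial_n^jw$, $j<m$, is therefore a polynomial of degree at most $m-j$. The polynomial $P:=\sum_{j<m}\phi_j(x')x_n^j/j!$ lies in $\PP_m$, has $|\nabla^mP|\lesssim1$, and has the same Dirichlet data as $w$. By \eqref{half}, applied to $w-P$, we get $|\nabla^{m+1}w|\lesssim1$ in $\HH\cap B_{1/2}$. If $\theta<\rho$, then $\limsup\ex_{w_k}(0,\theta)\leq C'\theta$ with $C'$ independent of $\theta$. This is a contradiction once $C'\theta<(2C_n)^{-1}$.
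\end{proof}

\begin{lemma}\label{dual}
Let $\mu$ be bounded, compactly supported, and zero outside $\Omega$. Set $\Phi:=E^\top*\dv^m\mu$. Then
\[
\Big|\int_\Omega U\cdot\mu\Big|\lesssim\int_0^\infty\!\!\int_\Sigma\ex\ \bx[\nabla^m\Phi]\,\frac{d\sigma\,dt}t.
\]
\end{lemma}

\begin{proof}
We first recall the reflection of \cite{Jo}. Given $v$ in $\Omega_\pm$, let $\tilde v:=v$ there and $\tilde v:=\sum_I\varphi_I\pi_Iv$ in $\Omega_\mp$. Here $I$ runs over the Whitney cubes of $\Omega_\mp$, and $\pi_I$ is the $L^2$ projection onto $\PP_m$ on a corkscrew ball of $\Omega_\pm(x_I,\ell(I))$. This extension reproduces $\PP_m$. Poincar\'e's inequality along Harnack chains then gives, for $0\leq i\leq j\leq m+1$ and $X\in\Omega_\mp$,
\begin{equation}\label{refl}
|\nabla^j\tilde v(X)|\lesssim d(X)^{i-j-n}\int_{\Omega_\pm\cap B(X,Cd(X))\cap\{d>d(X)/C\}}|\nabla^iv|.
\end{equation}
If $v\in C^\infty(\R^n)$, then $\nabla^j(\tilde v-v)=O(d^{m+1-j})$ locally, so $\tilde v\in C^m(\R^n)$. By mollification and \eqref{refl}, $v\in\dot W^{m,q}$ implies $\tilde v\in\dot W^{m,q}$.

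Extend $u$ from $\Omega_+$ and $\Phi\in\dot W^{m,s}$ from $\Omega_-$. Since $L^\top\Phi=\dv^m\mu$ in $\R^n$, $\Phi-\tilde\Phi\in V^s$, and $L\tilde u=0$ in $\Omega$,
\[
\int_\Omega U\cdot\mu=\fa(\tilde u,\Phi)=\fa(\tilde u,\tilde\Phi)=\int_0^\infty\!\!\int_{\R^n}A(\psi_t*\nabla^m\tilde u)\cdot(\psi_t*\nabla^m\tilde\Phi)\,dY\frac{dt}t.
\]
The last equality is Calder\'on's formula, with $\psi\in C_c^\infty(B_1)$ real, radial, and of mean zero. Write $\bx=\bx[\nabla^m\Phi]$.

Let $t\leq d/2$, where $d=d(Y)$, and let $x\in\Delta(\hat Y,d)$. Use interior estimates on one side of $\Sigma$, and \eqref{refl} with $i=m$ on the other, subtracting from $u$ an element of $\PP_m$. This gives
\[
|\psi_t*\nabla^m\tilde u(Y)|\lesssim(t/d)\,\ex(x,Cd),\qquad|\psi_t*\nabla^m\tilde\Phi(Y)|\lesssim d^{-1}\bx(x,Cd).
\]
Now let $t>d/2$ and $x\in\Delta(\hat Y,t)$. By \eqref{refl} with $i=j\leq m$, the mean oscillation of $\nabla^i\tilde v$ on $B(Y,t)$ is controlled by that of $\nabla^iv$ on $\Omega_\pm(x,Ct)$. In the second factor move one derivative onto $\psi_t$ and use \eqref{poinc}. We obtain
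\[
|\psi_t*\nabla^m\tilde u(Y)|\lesssim\ex(x,Ct),\qquad|\psi_t*\nabla^m\tilde\Phi(Y)|\lesssim t^{-1}\bx(x,Ct).
\]
Average both pairs of bounds over the indicated $x$ and apply Fubini's theorem.
\end{proof}

For a dyadic cube $Q$ let $W_Q:=\{Y\in\Omega:\ell(Q)\leq d(Y)\leq\ell(\hat Q),\ {\rm dist}(Y,Q)\leq4d(Y)\}$, and set
\[
U^*_Q:=\sup_{R\supseteq Q}\sup_{W_R}|U|,\qquad U^*_\eps(y):=\sup_{Q\ni y,\ \ell(Q)\geq\eps}U^*_Q,\qquad U^*:=U^*_0\geq\N U.
\]
In the next estimate it is essential that the constant multiplying $\delta$ does not depend on $p$.

\begin{proposition}\label{key}
For $1<p<\infty$ we have $\mathcal C\ex\leq C_p\M_pg+C\N U$, and for each dyadic cube $Q$,
\begin{equation}\label{GR}
\fint_Q(U^*-U^*_Q)\,d\sigma\leq C_p\inf_Q\M_pg+C\delta\,U^*_Q.
\end{equation}
\end{proposition}

\begin{proof}
Fix $x\in\Sigma$ and $0<\eps<r_0$. Put $\Lambda:=\sup_{r\geq r_0}|U_{x,r}|$ and
\[
\mathsf S:=\sup_{r\geq r_0}\fint_{\Delta(x,r)}\Big(\int_\eps^r\ex(y,t)^2\frac{dt}t\Big)^{1/2}d\sigma(y),\qquad
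\mathsf N:=\sup_{r\geq r_0}\fint_{\Delta(x,r)}\sup_{\eps\leq t\leq r}|U_{y,t}-U_{x,r}|\,d\sigma(y).
\]
These are finite because $U\in L^{2n}$. Note that $\ex(x,r)\lesssim\mathsf S$ for $r\geq r_0$.

\smallskip
{\bf Step one:} {\tt $\mathsf N\lesssim\mathsf S$.} Fix $r\geq r_0$ and let $\chi_{y,t}:=\one_{W(y,t)}/|W(y,t)|$. Linearizing the supremum, it suffices to prove $|\int U\cdot\mu|\lesssim r^{n-1}\mathsf S$ for
\[
\mu:=\int_{\Delta(x,r)}\xi(y)\big(\chi_{y,t(y)}-\chi_{x,r}\big)\,d\sigma(y),\qquad|\xi(y)|\leq1,\quad\eps\leq t(y)\leq r.
\]
In $\Omega_-$ we have $\nabla^m\Phi=K*\mu$, where the entries of $K$ are as in Lemma~\ref{kern}. Let $\bx=\bx[K*\mu]$ and $R_k:=\Delta(x,2^kr)\times(0,2^kr)$. We claim that
\begin{equation}\label{three}
\mathcal C\bx\lesssim1,\qquad\bx(y,t)\lesssim\frac t\eps,\qquad\bx(y,t)\lesssim k2^{-kn}\frac t{2^kr}\ \text{ on }R_k\setminus R_{k-1},\ k>5.
\end{equation}
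By \eqref{N1}, $|\int v\cdot\mu|\lesssim\|\N v\|_{L^1(\sigma)}$. So Lemma~\ref{kern}(2) and duality give $\int_{\Omega_-(z,\rho)}|K*\mu|^2d\lesssim\rho^{n-1}$ for all $z,\rho$. The first bound follows by Cauchy-Schwarz and Fubini. Next, $|K*\chi_{y,t}(Y)|\lesssim(t+|Y-y|)^{-n}$ in $\Omega_-$, so $|K*\mu|\lesssim1/\eps$ there. This is the second bound. Finally, $\int\mu=0$ gives $|K*\mu(Y)|\lesssim r^n|Y-x|^{-n-1}$ for $|Y-x|>4r$. This proves the third bound when $t\leq2^{k-3}r$. For larger $t$, combine it with $\int_{\Omega_-(x,4r)}|K*\mu|\,d\lesssim r^n$.

Now apply Lemma~\ref{dual} and \eqref{three}. By \eqref{tent}, the region $R_5\cap\{t\geq\eps\}$ contributes $\lesssim r^{n-1}\mathsf S$. By \eqref{small} at radius $\eps$, the region $R_5\cap\{t<\eps\}$ contributes $\lesssim\int_{\Delta(x,33r)}\ex(\cdot,2\eps)\,d\sigma\lesssim r^{n-1}\mathsf S$. By \eqref{small} again, $R_k\setminus R_{k-1}$ contributes $\lesssim k2^{-k}r^{n-1}\ex(x,2^{k+1}r)\lesssim k2^{-k}r^{n-1}\mathsf S$, which is summable.

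\smallskip
{\bf Step two:} {\tt Estimating $\mathsf S$.} Fix $r\geq r_0$ and set $R:=r/\theta$. Let $a(y,t):=|U_{y,t}-U_{x,R}|$ on $\Delta(x,R)\times[\eps,R]$, and $a:=0$ elsewhere. Take $L^2(dt/t)$ norms in Lemma~\ref{excess} and absorb. For $y\in\Delta(x,r)$ this gives
\[
\Big(\int_\eps^r\ex(y,t)^2\frac{dt}t\Big)^{1/2}\lesssim\ex(x,2R)+\Big(\int_\eps^R\big(\omega_g+\Lambda\omega_\nu+a\,\omega_\nu\big)^2(y,t)\frac{dt}t\Big)^{1/2}.
\]
We have $\omega_g(x,\cdot)\lesssim\M g(x)$, $\omega_\nu\lesssim\delta$, and $\ex(x,\rho)\to0$ as $\rho\to\infty$. Iterating Lemma~\ref{excess} therefore yields $\ex(x,2R)\lesssim\M g(x)+\delta\Lambda$. By Lemma~\ref{wilson}, the terms with $\omega_g$ and $\Lambda\omega_\nu$ have averages at most $C_p\M_pg(x)$ and $C\delta\Lambda$. For the last term let $a^*(z):=\sup\{a(y,t):|y-z|<t\}$, which is supported in $\Delta(x,2R)$. By Cauchy-Schwarz and Carleson's embedding theorem,
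\[
\int_\Sigma\Big(\int_0^\infty a^2\omega_\nu^2\frac{dt}t\Big)^{1/2}d\sigma\leq\|a^*\|_{L^1}^{1/2}\Big(\int_0^\infty\!\!\int_\Sigma a\,\omega_\nu^2\frac{d\sigma\,dt}t\Big)^{1/2}\lesssim\delta\|a^*\|_{L^1}.
\]
Also, $a^*(z)\leq\sup_{\eps\leq t\leq R}\big(|U_{z,t}-U_{x,2R}|+C\ex(z,2t)\big)+C\ex(x,2R)$, so $\|a^*\|_{L^1}\lesssim R^{n-1}(\mathsf N+\mathsf S)$. Altogether, $\mathsf S\leq C_p\M_pg(x)+C\delta(\Lambda+\mathsf N+\mathsf S)$. By Step one, if $\delta_0$ is small then
\begin{equation}\label{SN}
\mathsf S+\mathsf N\leq C_p\M_pg(x)+C\delta\Lambda.
\end{equation}
By monotone convergence this also holds with $\eps=0$.

\smallskip
{\bf Step three:} {\tt Conclusion.} Since $\Lambda\leq\N U(x)$, the bound on $\mathcal C\ex$ follows from \eqref{SN}. Given $x\in Q$, take $r_0=4\ell(Q)$, so that $\Lambda\leq U^*_Q$. Let $r=C\ell(Q)$ with $C$ large. If $y\in Q'\subseteq Q$ and $t=C\ell(Q')$, interior estimates give $|U-U_{y,t}|\lesssim\ex(y,t)$ on $W_{Q'}$. Hence
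\[
U^*(y)-U^*_Q\leq\sup_{t\leq r}\big(|U_{y,t}-U_{x,r}|+C\ex(y,t)\big),\qquad y\in Q,
\]
and \eqref{GR} follows from \eqref{SN}.
\end{proof}

\begin{lemma}\label{absorb}
There is $c_1=c_1(L)>0$ with the following property. Let $\mm(\X),\mm^*(\X)<\infty$ and $\delta\,\mm^*(\X)\leq c_1$. Let $U$ be any continuous function in $\Omega$ satisfying \eqref{GR} with some $0\leq H\in\X$ in place of $C_p\M_pg$. Suppose $U^*_\eps\in\X$ for each $\eps>0$, and $U^*_\eps\to0$ a.e. as $\eps\to\infty$. Then $U^*\in\X$ and $\|U^*\|_\X\lesssim\mm^*(\X)\|H\|_\X$.
\end{lemma}

\begin{proof}
With $a_Q:=U^*_Q-U^*_{\hat Q}\geq0$ we have $U^*_\eps=\sum_{\ell(Q)\geq\eps}a_Q\one_Q$ for all $\eps\geq0$. If $\ell(Q)\geq\eps$, then \eqref{GR} gives
\[
\sum_{Q'\subseteq Q}a_{Q'}\sigma(Q')\leq\int_{\hat Q}(U^*-U^*_{\hat Q})\,d\sigma\leq C_1\int_Q(H+\delta U^*_\eps)\,d\sigma.
\]
We invoke the Dor-Verbitsky theorem (see \cite{Ha}): if $\mu$ is a locally finite Borel measure without point masses, and $\lambda_Q\geq0$ satisfy $\sum_{Q'\subseteq Q}\lambda_{Q'}\leq\mu(Q)$ for all $Q$, then $\lambda_Q\leq\mu(E_Q)$ for some pairwise disjoint $E_Q\subseteq Q$. Thus, for each $\eps\geq0$, there is an operator $\T_\eps$ as in \eqref{Top} with
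\[
U^*_\eps\leq C_1\T_\eps(H+\delta U^*_\eps).
\]
Take $c_1:=1/(2C_1)$. For $\eps>0$, absorption gives $\|U^*_\eps\|_\X\leq2C_1\mm^*(\X)\|H\|_\X$. For $\eps=0$, let $\mathcal R:=C_1\delta\T_0$, which has norm at most $1/2$ on $\X$. Iteration gives $U^*\leq C_1\sum_{j<k}\mathcal R^j\T_0H+\mathcal R^kU^*$. As $\X$ embeds in $L^1_{\rm loc}$, monotone convergence shows that $\int_Q\mathcal R^kU^*=\sup_{\eps>0}\int_Q\mathcal R^kU^*_\eps=O(2^{-k})$. Hence $U^*\leq C_1\sum_{j\geq0}\mathcal R^j\T_0H\in\X$.
\end{proof}

For $U=\nabla^mu_F$, interior estimates give $U^*_\eps\in L^{2n}\cap L^\infty$ and $U^*_\eps=O(\eps^{-1/2})$. So Proposition~\ref{key} with $p=2$ and Lemma~\ref{absorb} provide $c_2=c_2(L)>0$ such that, for $F\in\mathscr F$,
\begin{equation}\label{Rq}
\|\N(\nabla^mu_F)\|_{L^q}\leq C_q\|g\|_{L^q}\quad\text{if }2n\leq q<\infty\text{ and }\delta q\leq c_2,
\end{equation}
and the same holds for $L^\top$.

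\begin{lemma}\label{bil}
Let $\varphi\in C_c^\infty(\R^n)$ and $\Phi:=E^\top*\dv^m(\one_\Omega A^\top\nabla^m\varphi)$. There is a matrix $k$ of kernels as in Lemma~\ref{kern}, depending only on $L$, such that
\begin{equation}\label{layer}
\one_\Omega\nabla^{m-1}\varphi-\nabla^{m-1}\Phi=k*\big((\nu\otimes\nabla^{m-1}\varphi)\,\sigma\big).
\end{equation}
Moreover, for $1<q<\infty$,
\begin{equation}\label{bilin}
|\fa_\Omega(u_F,\varphi)|\leq C_q\big(\|g\|_{L^q}+\|\N(\nabla^mu_F)\|_{L^q}\big)\|\nabla^{m-1}\varphi\|_{L^{q'}(\sigma)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\varphi_\gamma:=\one_\Omega\partial^\gamma\varphi$. For $|\gamma|=m-1$ we have $\partial_j\varphi_\gamma=\varphi_{\gamma+e_j}-\nu_j(\partial^\gamma\varphi)\sigma$. Let $|\lambda|=m-1$ and $|\beta|=m$, and move derivatives alternately out of and into the subscript. This shows that $\partial^\lambda\varphi_\beta-\partial^\beta\varphi_\lambda$ is a sum of derivatives of order $m-1$ of the measures $\pm\nu_j(\partial^\gamma\varphi)\sigma$, $|\gamma|=m-1$. Substituting in the formula for $\partial^\lambda\Phi$ and using $E^\top*L^\top\varphi_\lambda=\varphi_\lambda$ gives \eqref{layer}.

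By \eqref{layer} and Lemma~\ref{kern}(1), $\|\mathcal A\,\bx[\nabla^m\Phi]\|_{L^{q'}}\leq C_q\|\nabla^{m-1}\varphi\|_{L^{q'}(\sigma)}$. Now \eqref{bilin} follows from Lemma~\ref{dual}, \eqref{tent}, and the bound on $\mathcal C\ex$ in Proposition~\ref{key} with $p=(1+q)/2$.
\end{proof}

\section{Proof of the Main Result}

\begin{proposition}\label{smooth}
Let $1<p\leq s$ and $\delta p'\leq c_2$. For $F\in\mathscr F_0$, $u=u_F$, $X\in\Omega$, and each constant $a$,
\begin{equation}\label{point}
|\nabla^{m-1}u(X)-a|\leq C_p\sum_{k\geq0}2^{-k/2}\Big(\fint_{\Delta(\hat X,2^kd(X))}|f-a|^p\,d\sigma\Big)^{1/p}.
\end{equation}
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{avg}
\langle\nabla^{m-1}u_F\rangle_{x,r}\leq C_p\,r^{(1-n)/p}\|f\|_{L^p}\qquad\text{for }F\in C_c^\infty(\R^n).
\end{equation}
Normalize $x=0$, $r=1$, and take $h\in C_c^\infty(\Omega(0,1))$ with $\|h\|_{L^{2n}}\leq1$. Convolution with $E^\top$ produces $Z\in\mathscr F$ with $\fa(\varphi,Z)=\int\nabla^{m-1}\varphi\cdot h$ for all $\varphi\in C_c^\infty(\R^n)$, and $|\nabla^mZ(Y)|\lesssim(1+|Y|)^{1-n}$. Let $z$ be the variational solution for $L^\top$ with datum $Z$. By \eqref{Rq}, $\|\N(\nabla^mz)\|_{L^{p'}}\leq C_p$. The function $G:=Z-z$ satisfies
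\begin{equation}\label{green}
G\in V^{2n},\qquad\N(\nabla^mG)\in L^{p'}(\sigma),\qquad\fa(v,G)=\int\nabla^{m-1}v\cdot h\quad\text{for }v\in V^s.
\end{equation}
Take $v=u_F-F$ and use $\fa(u_F,G)=0$. This gives
\[
\int\nabla^{m-1}u_F\cdot h=\fa_\Omega(F,z)+\Big(\int\nabla^{m-1}F\cdot h-\fa_\Omega(F,Z)\Big).
\]
Apply Lemma~\ref{bil} to $L^\top$, with $\varphi=F$. By \eqref{bilin}, the first term is at most $C_p\|f\|_{L^p}$. By Fubini and \eqref{layer}, the second equals $\int h\cdot k*((\nu\otimes f)\sigma)$, which is $\lesssim\int|f|(1+|y|)^{1-n}d\sigma\leq C_p\|f\|_{L^p}$. This proves \eqref{avg}.

In \eqref{point} we may take $a=0$, after subtracting a polynomial. Let $B^k:=B(\hat X,r_k)$ with $r_k:=2^{k+3}d(X)$, and set
\[
F_k:=P_{B^k}+\zeta_{B^k}(F-P_{B^k}),\qquad a_k:=\Big(\fint_{\Delta(\hat X,Cr_k)}|f|^p\,d\sigma\Big)^{1/p}.
\]
By \eqref{tele} with $t\to0$ and \eqref{avg}, $\langle\nabla^{m-1}u_{F_k}\rangle_{\hat X,r_k}\leq C_pa_k$. In particular, $|\nabla^{m-1}u_{F_0}(X)|\leq C_pa_0$. Since $F_{k+1}=F_k=F$ in $B^k$, \eqref{decay} gives
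\[
|\nabla^{m-1}(u_{F_{k+1}}-u_{F_k})(X)|\leq C_p2^{-k/2}a_{k+1},\qquad|\nabla^{m-1}(u_F-u_{F_k})(X)|=O(2^{-k/2}).
\]
Summing over $k$ proves \eqref{point}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\mm(\X)\geq1$, \eqref{thr} implies $\delta\leq\delta_0$ if $c$ is small. As $\M_p$ increases with $p$, we may replace the exponent in (i) by $\min\{p,p_\X,s\}$. Thus, for small $c$, it suffices to work with $p\in(1,s]$ such that $\delta p'\leq c_2$ and $\M_p$ is bounded on $\X$; the exponent $\min\{p_\X,s\}$ is always of this kind. In particular, $\X\subset L^p_{\rm loc}(\sigma)$.

\smallskip
{\bf Step one:} {\tt Existence and (i).} Take $F^i$ from Lemma~\ref{ext}(1). Let $u^i:=u_{F^i}$, and let $T^i_y$ be the Taylor polynomial of $F^i$ of order $m-1$ at $y$. The function $H:=\M_p\M f+\M f(x_0)$ is finite a.e. By \eqref{point} and \eqref{N3}, for each aperture,
\begin{equation}\label{low}
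|\nabla^j(u^i-T^i_y)(X)|\leq C_p\,d(X)^{m-1-j}H(y),\qquad X\in\Gamma_\kappa(y),\quad j\leq m-1.
\end{equation}
Since $T^i_y\to T_y$ for a.e. $y$, the $u^i$ are locally uniformly bounded in $\Omega$. A subsequence converges with all derivatives, locally uniformly, to a null-solution $u$. Then \eqref{low} holds for $u-T_y$, which gives the boundary conditions of order less than $m-1$. By dominated convergence, \eqref{point} holds for $u$ and $f$. With $a=0$ this gives \eqref{pw}, and hence the estimate in $\X$. With $a=f(y)$, where $y$ is an $L^p$-Lebesgue point of $f$ and $\M_pf(y)<\infty$, it gives the boundary conditions of order $m-1$.

\smallskip
{\bf Step two:} {\tt Uniqueness.} Let $u$ solve \eqref{DP} with $\dot f=0$. By dominated convergence and \eqref{N1}, $\N^\eps_{\kappa'}(\nabla^{m-1}u)\to0$ in $L^p_{\rm loc}$ as $\eps\to0$, for each $\kappa'$. By \eqref{N3} and interior estimates, for some $\kappa'$ and a.e. $y$,
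\begin{equation}\label{u0}
|\nabla^ju(X)|\lesssim d(X)^{m-1-j}\N_{\kappa'}^{Cd(X)}(\nabla^{m-1}u)(y),\qquad X\in\Gamma_3(y),\quad j\leq m.
\end{equation}
By \eqref{N1}, $\nabla^ju$ is in $L^s$ on bounded subsets of $\Omega$ for $j<m$. Fix $\zeta\in C_c^\infty(\R^n)$. As in Lemma~\ref{loc}, $L(\zeta u)=[L,\zeta]u$ is a bounded functional on $V^{2n}$. So there is $v\in V^s$ with $Lv=L(\zeta u)$ in $\Omega$.

Given $h\in C_c^\infty(\Omega)$, take $G$ as in \eqref{green} (after scaling). By \eqref{N3}, $|\nabla^jG|\lesssim d^{m-j}\N_{\kappa'}(\nabla^mG)(y)$ in $\Gamma_3(y)$ for $j\leq m$. Let $\eta_\eps$ be a standard cutoff which vanishes for $d<\eps$ and equals one for $d>2\eps$. Then
\[
\fa_\Omega(\eta_\eps\zeta u,G)\to\int\nabla^{m-1}(\zeta u)\cdot h,\qquad\fa_\Omega(\zeta u,\eta_\eps G)=\fa(v,\eta_\eps G)\to\int\nabla^{m-1}v\cdot h.
\]
The two left sides differ only by terms in which $\eta_\eps$ is differentiated. By \eqref{u0}, for a fixed surface ball $\Delta$, the difference is at most $C_\zeta\int_\Delta\N_{\kappa'}^{C\eps}(\nabla^{m-1}u)\,\N_{\kappa'}(\nabla^mG)\,d\sigma\to0$. Hence $\zeta u-v$ is a polynomial $P\in\PP_{m-1}$ in the connected set $\Omega$. In a ball centered on $\Sigma$ and disjoint from ${\rm supp}\,\zeta$ we then have $\nabla^mv=0$. So $v$ is a polynomial there, and it vanishes in $\Omega_-$. Thus $P=0$.

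We have shown that $u$, extended by zero, belongs to $W^{m,s}_{\rm loc}(\R^n)$. By \eqref{N1}, $\langle\nabla^{m-1}u\rangle_{x,r}$ stays bounded as $r\to\infty$. So \eqref{decay} forces $\nabla^{m-1}u=0$, and \eqref{u0} gives $u=0$.

\smallskip
{\bf Step three:} {\tt Proof of (ii).} Let $g\in\X$ and $U=\nabla^mu$. By Lemma~\ref{ext}(1), each $\nabla^mu^i$ satisfies \eqref{GR} with $\M_p\M g$ in place of $\M_pg$. By \eqref{point} and interior estimates, $\sup_{W_R}|\nabla^mu^i|\leq C_p\ell(R)^{-1}\inf_RH$, uniformly in $i$. Hence $(\nabla^mu^i)^*_Q\to U^*_Q$ for each $Q$, and by Fatou's lemma $U$ satisfies the same inequality. Likewise, $U^*_\eps\leq C_p\eps^{-1}\M_pf\in\X$. Lemma~\ref{absorb} and \eqref{N1} now give $\|\N_\kappa(\nabla^mu)\|_\X\leq C\|g\|_\X$.

Conversely, suppose $\N_\kappa(\nabla^mu)\in\X$, and let $H_1:=\N_{\kappa'}(\nabla^mu)\in\X$ with $\kappa'$ large. By \eqref{N3}, $|f(y)-f(z)|\lesssim|y-z|(H_1(y)+H_1(z))$ for a.e. $y,z$. So \eqref{Ft} gives $|\nabla^mF_t|\lesssim\M H_1$ on $\Sigma$, while $\nabla^{m-1}F_t\to f$ in $L^1_{\rm loc}(\sigma)$. Hence $|\int f\,\partial_\tau\varphi\,d\sigma|\lesssim\int|\varphi|\M H_1\,d\sigma$ for all test functions, that is, $|\nabla_\tau f|\lesssim\M H_1$.

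\smallskip
{\bf Step four:} {\tt Proof of (iii).} The domain $\Omega_-$ satisfies the same hypotheses as $\Omega$. For $F\in C_c^\infty(\R^n)$ let $u^\pm$ be the variational solutions in $\Omega_\pm$. By \eqref{point} they solve \eqref{DP}, so (ii) applies to them. The function $w:=u^++u^--F$ equals $u^\pm$ in $\Omega_\pm$, and \eqref{bilin} gives $|\fa(w,\varphi)|\leq C\|g\|_{L^q}\|\nabla^{m-1}\varphi\|_{L^{q'}(\sigma)}$. By Hahn-Banach, $Lw=\sum_{|\beta|=m-1}\partial^\beta(h_\beta\sigma)$ in $\R^n$, with $\|h_\beta\|_{L^q}\leq C\|g\|_{L^q}$. Then $\nabla^mw-\sum(\nabla^m\partial^\beta E)*(h_\beta\sigma)$ is an entire null-solution whose absolute means over large balls tend to zero, so it vanishes. Adding an element of $\PP_{m-1}$ to $F$ changes neither $\nabla^mw$ nor $g$. We may therefore take $F=F^i$ and pass to weak limits of the densities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
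Given $\xi\perp\mathbf n$, write $L(\xi+\tau\mathbf n)=\sum_{j\leq2m}L_j\tau^j$. On $(\mathbb C^M)^{2m}$ let $\A=\A(\xi)$ be the companion matrix
\[
\A(b_0,\dots,b_{2m-1}):=\Big(b_1,\dots,b_{2m-1},-L_{2m}^{-1}\sum_{j<2m}L_jb_j\Big).
\]
Its eigenvalues are not real. Let $\Pi_\pm$ be its spectral projections for $\pm{\rm Im}\,\tau>0$, with ranges $\mathcal E_\pm$. Let $\pi_0$ and $\pi_D$ be the projections onto the first block and the first $m$ blocks. The solutions of the equation in \eqref{SL} which decay at $\pm\infty$ are $\pi_0e^{it\A}b$ with $b\in\mathcal E_\pm$, and their Dirichlet data vanish exactly when $\pi_Db=0$.

\smallskip
{\bf Step one:} {\tt Necessity of \eqref{SL}.} Suppose that $0\neq b\in\mathcal E_+(\xi_0)$ and $\pi_Db=0$. For $X=x'+t\mathbf n$ with $t>0$, set $w_\xi(X):=e^{ix'\cdot\xi}\pi_0e^{it\A(\xi)}\Pi_+(\xi)b$. Take $0\neq\phi\in C_c^\infty(\mathbf n^\perp)$ and, for large $R$, the null-solution $u_R:=\int\phi(\eta)\,w_{\xi_0+\eta/R}\,d\eta$. With $\check\phi(x'):=\int\phi(\eta)e^{ix'\cdot\eta}d\eta$, integration by parts in $\eta$ gives
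\[
\partial^\gamma u_R=\check\phi(x'/R)\,\partial^\gamma w_{\xi_0}+O\big(R^{-1}e^{-c't}(1+|x'|/R)^{-n}\big).
\]
So $\|\N_\kappa(\nabla^{m-1}u_R)\|_{L^p}\approx R^{(n-1)/p}$, while the datum has norm $O(R^{(n-1)/p-1})$. Thus ${\rm(D}_p{\rm)}$ fails.

\smallskip
{\bf Step two:} {\tt Homogeneous solutions in a wedge.} (See \cite{KMR} for the general theory of such solutions.) Assume \eqref{SL} and take $\xi=e_1$, $\mathbf n=e_2$. Let $\Omega_\theta$ be the product of $\R^{n-2}$ with the sector $0<\arg(x_1+ix_2)<\pi+\theta$. It has $\delta\leq\theta$. Put $\rho:=|(x_1,x_2)|$. For $0\neq b\in\ker\pi_D$ and $\lambda\notin\mathbb Z$ define
\[
u_\lambda:=\pi_0(x_1I+x_2\A)^{\lambda+m-1}b,
\]
continuing the power from the positive $x_1$-axis. Since $\sum L_j\pi_0\A^j=0$, this is a nonzero homogeneous null-solution. Its derivatives of order $m-1$ in $x_1,x_2$ form a nonzero multiple of $\pi_D(x_1I+x_2\A)^\lambda b$. The latter vanishes on the first face of $\Omega_\theta$. On the second face it equals $\rho^\lambda D(\lambda,\theta)b$, where
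\[
D(\lambda,\theta):=\pi_D\,e^{i\pi\lambda J}(I\cos\theta+\A\sin\theta)^\lambda\big|_{\ker\pi_D},\qquad J:=\Pi_+-\Pi_-.
\]
Use block notation on $\mathbb C^{mM}\oplus\mathbb C^{mM}$. For either choice of sign,
\begin{equation}\label{Dexp}
D(\pm(1+z),\theta)=\mp(i\pi zJ_{12}+\theta\A_{12})+O(|z|^2+\theta^2).
\end{equation}
By \eqref{SL}, $\mathcal E_\pm$ are graphs $\{(a,S_\pm a)\}$, and $S_+-S_-$ is invertible. Writing $(0,b')=(a,S_+a)-(a,S_-a)$ shows that $J_{12}=2(S_+-S_-)^{-1}$. The restriction of $\A$ to $\mathcal E_\pm$ is similar to $\A_{11}+\A_{12}S_\pm$. Therefore, summing over the eigenvalues $\tau$ of $\A$,
\[
{\rm Re}\,{\rm tr}\Big(\frac i\pi J_{12}^{-1}\A_{12}\Big)={\rm Re}\,\frac i{2\pi}\big({\rm tr}\,\A|_{\mathcal E_+}-{\rm tr}\,\A|_{\mathcal E_-}\big)=-\frac1{2\pi}\sum_\tau|{\rm Im}\,\tau|<0.
\]
By \eqref{Dexp} and Rouch\'e's theorem, for small $\theta$ the function $\det D(\pm(1+z),\theta)$ has exactly $mM$ zeros $z$ near $0$. They depend continuously on $\theta$, and the quotients $z/\theta$ tend to the eigenvalues of $\frac i\pi J_{12}^{-1}\A_{12}$. So $a_\pm(\theta):=-\min{\rm Re}\,z$ is continuous and $a_\pm(\theta)\approx\theta$.

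In case (a), choose $\theta$ with $a_-(\theta)=1/p'$ and put $k=m-1$. In case (b), choose $\theta$ with $a_+(\theta)=1/p$ and put $k=m$. Then $\delta$ obeys the asserted bound. In both cases we obtain $\lambda$ and $b\neq0$ with $D(\lambda,\theta)b=0$ and ${\rm Re}\,\lambda+m-1-k=-1/p$.

\smallskip
{\bf Step three:} {\tt Failure of the estimates.} Let $\zeta:=\zeta_{B(0,1)}$ and $\eps\to0^+$. On ${\rm supp}\,\zeta$ we have $|\nabla^ku_{\lambda+\eps}|\lesssim\rho^{\eps-1/p}$, with the reverse inequality in a fixed subsector. The derivatives of lower order are bounded and continuous up to the boundary. Hence $\|\N_\kappa(\nabla^k(\zeta u_{\lambda+\eps}))\|_{L^p}\approx\eps^{-1/p}$. On the other hand, $D(\lambda+\eps,\theta)b=O(\eps)$. So for the trace of $\zeta u_{\lambda+\eps}$, the norm on the right side of ${\rm(D}_p{\rm)}$, respectively ${\rm(R}_p{\rm)}$, is $O(1+\eps^{1-1/p})$.

In $\Omega_\theta$ we have $L(\zeta u_{\lambda+\eps})=\sum_{|\alpha|\leq2m-1-k}\partial^\alpha h_\alpha$, with $|h_\alpha|\lesssim\rho^{-1/p}\one_{B(0,2)}$. Extend each $h_\alpha$ by zero. Add a uniformly bounded function, supported in a fixed ball outside $\overline{\Omega_\theta}$, so that the resulting distribution $h$ has vanishing moments up to order $2m$. Since $\int_{B(X,r)}\rho^{-1/p}\lesssim r^{n-1/p}$ and $p>1$, the potential $E*h$ belongs to $C^k(\R^n)$. Its derivatives of order at most $k$ are $O((1+|X|)^{-n-1})$, uniformly in $\eps$. Thus $\zeta u_{\lambda+\eps}-E*h$ solves \eqref{DP} for $\X=L^p$, with data of bounded norm, while the nontangential maximal function of its $k$-th gradient has $L^p$ norm tending to infinity.
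\end{proof}

\end{document}
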